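\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\bdy}{\partial}
\newcommand{\bdyi}{\partial_\infty}
\newcommand{\cover}[1]{\widetilde{#1}}
\newcommand{\from}{\colon}

\begin{document}

\title[To Cannon--Thurston maps]{From sutured hierarchies to Cannon--Thurston maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every orientable cusped hyperbolic three-manifold of finite volume has a Cannon--Thurston map.
That is, its fundamental group acts on a circle which maps continuously and equivariantly onto the sphere at infinity.
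This was known for manifolds that fibre or that admit a veering triangulation.
The proof circularly orders the sutures of a Gabai hierarchy.

We also show that these maps can be very far from unique.
Each veering triangulation with orientable foliations gives infinitely many inequivalent Cannon--Thurston maps, none of which is a cover of another map.
This applies to the figure-eight knot complement.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Suppose that $M$ is a finite-volume hyperbolic three-manifold.
Following Manning, Schleimer, and Segerman~\cite[Section~13]{MSS}, a \emph{Cannon--Thurston map} for $M$ is an action of $\pi_1(M)$ on a circle, together with a continuous equivariant map from that circle to $\bdyi\HH^3$.
The image is closed and invariant, so any such map is a sphere-filling curve.
The first question to ask is which manifolds have one.

Cannon and Thurston~\cite{CT} construct these maps for closed manifolds that fibre over the circle.
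Fenley~\cite{Fenley} and Frankel~\cite{Frankel} replace the fibration by a suitable flow.
Fenley and Mosher~\cite{FM}, using the flows of Gabai and Mosher~\cite{Mosher}, find a quasigeodesic flow on each closed orientable hyperbolic three-manifold with positive first Betti number.
So all of these closed manifolds have Cannon--Thurston maps.
For the current theory in the closed case see~\cite{CL, FMP}.

Less is known when $M$ has cusps.
Alperin, Dicks, and Porti~\cite{ADP} treat the figure-eight knot, and Bowditch~\cite{Bowditch} treats all fibred manifolds.
The first non-fibred examples appear in~\cite{MSS}, where a Cannon--Thurston map is built from any veering triangulation.
However, not every cusped manifold admits a veering triangulation~\cite{Hall}.

\subsection{Our results}

We settle the existence question for orientable cusped manifolds.

\begin{theorem}
\label{Thm:Main}
Suppose that $M$ is an orientable cusped hyperbolic three-manifold of finite volume.
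Then $M$ has a Cannon--Thurston map.
\end{theorem}

In particular, every hyperbolic knot or link group has an invariant sphere-filling curve.
The proof constructs no flow and no triangulation.
It is an induction up a sutured hierarchy, and the statement carried by the induction is the following.
Our conventions for sutured manifolds are in Section~\ref{Sec:Sutured}.

\begin{theorem}
\label{Thm:Sutured}
Suppose that $(N,s)$ is a connected taut sutured manifold.
Suppose that $\pi_1(N)$ is realised as a geometrically finite kleinian group of infinite covolume, and that $\iota\from\cover N\to\HH^3$ is equivariant and Lipschitz.
Then the preimage of $s$ in $\cover N$ embeds equivariantly, as a dense open set, in a circle $K$ on which $\pi_1(N)$ acts.
Furthermore, $\iota$ extends from this set to a continuous map $K\to\HH^3\cup\bdyi\HH^3$.
\end{theorem}

So the limit set and the lifted sutures together form a single invariant closed curve.

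We next ask how many Cannon--Thurston maps a manifold can have.
As in~\cite{MSS}, two maps are \emph{equivalent} if they differ by homeomorphisms of the circle and of the sphere.
When an action lifts to a finite cover of the circle, composition with the covering gives a new map.
Fenley, Mann, and Potrie~\cite{FMP} point out such lifts in the surface case.
To exclude this trivial source of examples, we call a Cannon--Thurston map \emph{primitive} if one of its fibres is a single point.

\begin{theorem}
\label{Thm:Many}
Suppose that $M$ has a finite transverse veering triangulation with orientable foliations.
Then, for each $k\geq2$, there is a primitive Cannon--Thurston map $\Phi_k$ for $M$ whose largest finite fibres have exactly $2k$ points.
In particular, the maps $\Phi_k$ are pairwise inequivalent, and none is equivalent to the map induced by any veering triangulation.
\end{theorem}

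The foliations always become orientable in a cover of degree at most two.
They are already orientable for the figure-eight knot complement.
By contrast, a cusped manifold has only finitely many veering triangulations~\cite{BTZ}, and the figure-eight knot complement has just one~\cite{SS}.

\subsection{Outline}

In Section~\ref{Sec:Sutured} we recall Gabai's hierarchies and lift them to the universal cover.
In Section~\ref{Sec:Orders} we define the circular orders carried by the induction.
Section~\ref{Sec:Estimates} contains all of the hyperbolic estimates, which rest on an inequality of Floyd~\cite{Floyd}.
In Section~\ref{Sec:Two} we glue two orders along a surface, and in Section~\ref{Sec:Tree} we glue a tree of them.
We prove Theorems~\ref{Thm:Main} and~\ref{Thm:Sutured} in Section~\ref{Sec:Proof}.
Section~\ref{Sec:Many} proves Theorem~\ref{Thm:Many}, and is independent of the earlier sections.

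Several ideas have precedents.
Building dynamics by climbing a sutured hierarchy is the strategy of Gabai and Mosher~\cite{Gabai, Mosher}.
Anderson and Maskit~\cite{AM} study limit sets by induction over combination theorems.
Our rule for breaking ties is a relative of the leftmost rule of Calegari and Dunfield~\cite{CD}.
We borrow the word ``coast'' from~\cite{FSS}.
Ordering an oriented tree by keeping track of turns, as in Section~\ref{Sec:Many}, is related to work of Dicks and \v{S}uni\'c~\cite{DS}.

\section{Sutured manifolds}
\label{Sec:Sutured}

\subsection{Hierarchies}

We use a special case of Gabai's definitions~\cite{Gabai}, in which there are no toral sutures and each annular suture is shrunk to its core.

\begin{definition}
A \emph{sutured manifold} $(N,s)$ is a compact oriented three-manifold $N$, without closed components, together with an oriented closed one-manifold $s\subset\bdy N$.
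We require that $s$ meets every component of $\bdy N$ and divides $\bdy N$ into surfaces $R_+$ and $R_-$.
We coorient $R_+$ outwards and $R_-$ inwards.
With the resulting orientations, we require that $\bdy R_+=\bdy R_-=s$.

We call $(N,s)$ \emph{taut} if $N$ is irreducible and the surfaces $R_\pm$ are incompressible and minimise the Thurston norm in $H_2(N,s)$.
We call it a \emph{product} if it has the form $(R\times[-1,1],\bdy R\times\{0\})$.
\end{definition}

\begin{definition}
Suppose that $S\subset N$ is a connected, cooriented, properly embedded surface.
We call $S$ \emph{good} if $\bdy S$ is non-empty and transverse to $s$, and every component of $\bdy S$ meets $s$.
The points of $\bdy S\cap s$ are the \emph{corners} of $S$.
They cut $\bdy S$ into compact arcs, called \emph{sides}, which lie alternately in $R_+$ and $R_-$.
\end{definition}

Cutting $N$ along $S$ gives a manifold $N'$ with two copies $S_+$ and $S_-$ of $S$ in its boundary.
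The coorientation points outwards along $S_+$.
We add $S_+$ to $R_+$ and $S_-$ to $R_-$.
This gives the \emph{decomposition} $(N',s')$ of $(N,s)$ along $S$.
Note that $s'$ consists of $s$, cut at the corners, together with exactly one of the two copies of each side.

\begin{theorem}[Gabai]
\label{Thm:Gabai}
Suppose that $(N,s)$ is connected and taut.
Then there is a finite sequence of decompositions along good surfaces which starts with $(N,s)$, has all terms taut, and ends with a product.
If $H_2(N,\bdy N)\neq0$ then the first surface may be taken to be non-separating. \qed
\end{theorem}

Gabai~\cite[Theorems~3.13 and~4.2]{Gabai} provides connected surfaces with non-empty boundary.
These meet each component of $R_\pm$ in parallel, coherently oriented, non-separating arcs or curves.
Finger moves make such a surface good without changing the decomposition; see Juh\'asz~\cite[Lemma~4.5]{Juhasz}.

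Suppose that $S$ is good and $(N',s')$ is taut.
Then $S_\pm$ is cut out of an incompressible surface in $\bdy N'$ by proper arcs.
So $S_\pm$ is $\pi_1$--injective in $N'$.
It follows that $S$ and the components of $N'$ are $\pi_1$--injective in $N$.

\subsection{Regions and faces}

We now describe a decomposition as it appears in the universal cover.

\begin{definition}
A \emph{region} is a simply connected oriented three-manifold $X$, possibly non-compact, whose boundary is divided as above by a non-empty one-manifold $s(X)$ into surfaces $R_\pm(X)$.
We require that all components of $R_\pm(X)$ are simply connected.

An \emph{upper face} of $X$ is a connected subsurface $F$, cut out of $R_+(X)$ by a locally finite family of disjoint compact proper arcs, with the following property.
Each component of $\bdy F$ is a concatenation of compact \emph{sides}, which are alternately cutting arcs and subarcs of $s(X)$.
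We say that $X$ \emph{owns} the sides that lie in $s(X)$.
The endpoints of sides are the \emph{corners} of $F$.
We define \emph{lower faces} in the same way, using $R_-(X)$.
\end{definition}

Suppose that $F$ is an upper face of $X$ and a lower face of $X'$, with the same orientation and the same sides.
Suppose that each side is owned by exactly one of $X$ and $X'$.
Then we may \emph{glue} to obtain $X\cup X'$; we say that $X'$ is \emph{above} $X$.
We obtain $s(X\cup X')$ from $s(X)\cup s(X')$ by deleting the interiors of the sides of $F$.
The points that remain are said to \emph{survive}.

Let $R$ be the component of $R_+(X)$ containing $F$.
Each side $a$ owned by $X'$ cuts off from $R$ a subsurface $P_a$ which meets $F$ only along $a$.
The components of $R_+(X\cup X')$ are of two kinds.
\begin{itemize}
\item An \emph{old} component is a component of $R_+(X)$ other than $R$.
\item An \emph{enlarged} component is a component of $R_+(X')$, with $P_a$ attached along each side $a$ of $F$ in its boundary.
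\end{itemize}
There is a similar description of $R_-(X\cup X')$.
So $X\cup X'$ is again a region.

Suppose that $S$ is good and that both $(N,s)$ and $(N',s')$ are taut.
The lifts of $S$ cut the region $\cover N$ into regions which we call \emph{pieces}.
Each piece is the universal cover of a component of $N'$.
The lifts of $S$ in its boundary are disjoint faces, and the pieces are glued along these in the pattern of a tree.

\section{Circular orders}
\label{Sec:Orders}

Suppose that $\Sigma$ is a circularly ordered set.
We write $[p,q]$ for the closed interval running positively from $p$ to $q$.
Disjoint subsets $A$ and $B$ \emph{link} if there are $a,a'\in A$ and $b,b'\in B$ so that $a,b,a',b'$ occur in that order.

A \emph{cut} of a circularly ordered set $Q$ is a linear order on $Q$ that induces the circular order.
Suppose that $Q\subset\Sigma$ has at least two points.
Each point of $\Sigma-Q$ determines a cut of $Q$, by reading around from that point.
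The points determining a given cut form a convex set, possibly empty, which we call the \emph{gap} over that cut.
A subset of $\Sigma-Q$ lies in a single gap if and only if it does not link $Q$.

The boundary of a simply connected oriented surface has a \emph{planar order}.
Here three points are positively ordered if the legs of an embedded tripod ending at them occur anticlockwise.

\begin{definition}
\label{Def:Taut}
Suppose that $X$ is a region.
A circular order on $s(X)$ is \emph{taut} if it has the following properties.
\begin{enumerate}
\item[(T1)] Each compact subarc of $s(X)$, ordered by its orientation, is a closed interval.
\item[(T2)] For each component $R$ of $R_\pm(X)$, the order on $\bdy R$ is the planar order.
\item[(T3)] Boundaries of distinct components of $R_+(X)$ do not link. The same holds for $R_-(X)$.
\end{enumerate}
\end{definition}

Properties (T2) and (T3) have the following immediate consequence.

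\begin{lemma}
\label{Lem:Corners}
In a taut order, the corners of a face $F$ occur in the planar order of $\bdy F$.
The corner sets of two disjoint upper faces do not link, and likewise for two disjoint lower faces. \qed
\end{lemma}

Suppose that a one-manifold $\Sigma$ has a circular order satisfying (T1).
Then the order is dense and separable.
We add one \emph{ideal point} for each cut of $\Sigma$ having neither a first nor a last element.
The result is a circle, which we call the \emph{completion} of $\Sigma$.
It contains $\Sigma$ as a dense open set.

We use the ball model of $\HH^3$, and give the closed ball its euclidean metric.
Suppose that $\iota\from\Sigma\to\HH^3$ is continuous.
The \emph{size} of a subset of the domain of $\iota$ is the euclidean diameter of its image.

\begin{definition}
The order on $\Sigma$ is \emph{continuous} if $\iota$ extends to a continuous map from the completion to the closed ball.
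\end{definition}

Since the completion is a compact circle, each of the following is equivalent to continuity.
\begin{enumerate}
\item[(C1)] The map $\iota$ has a limit at every ideal point.
\item[(C2)] For every $\epsilon>0$, some finite subset of $\Sigma$ divides it into closed intervals of size less than $\epsilon$.
\end{enumerate}

\begin{definition}
Suppose that $(N,s)$ is connected and taut, and that $\iota\from\cover N\to\HH^3$ is given.
A \emph{coast} for $N$ is a taut, continuous, $\pi_1(N)$--invariant circular order on $s(\cover N)$.
\end{definition}

\section{Estimates at infinity}
\label{Sec:Estimates}

We need two facts about a geometrically finite kleinian group $\Gamma$.
\begin{itemize}
\item Fix a word length on $\Gamma$. Then there is a constant $C$ so that $d_{\HH}(0,g(0))\geq2\log(1+|g|)-C$ for all $g\in\Gamma$. This is due to Floyd~\cite{Floyd}.
\item Geometrically finite subgroups of $\Gamma$ are undistorted in $\Gamma$. See~\cite[Corollary~1.6]{Hruska}.
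\end{itemize}

Suppose that $N$ is a compact connected riemannian manifold, possibly with boundary.
We call $N$ \emph{kleinian} if it comes with a realisation of $\pi_1(N)$ as a geometrically finite kleinian group and with an equivariant Lipschitz map $\iota\from\cover N\to\HH^3$.
Fix a basepoint $o\in\cover N$.
Let $B_n\subset\cover N$ be the ball of radius $n\geq1$ about $o$.

\begin{lemma}
\label{Lem:Floyd}
Suppose that $N$ is kleinian.
For each $L$ there is a constant $C$ as follows.
Suppose that $\alpha$ is an $(L,L)$--quasigeodesic in $\cover N$, parametrised by arc length, that misses $B_n$.
Then $\alpha$ has size at most $C/n$.
\end{lemma}

\begin{proof}
At $x\in\HH^3$ the euclidean length element is at most $2e^{-d_{\HH}(0,x)}$ times the hyperbolic one.
So, by Floyd's inequality, at distance $r$ from $o$ the map $\iota$ multiplies lengths by $O(r^{-2})$.
The part of $\alpha$ inside $B_r$ has length $O(r)$.
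Thus the part in $B_{2r}-B_r$ has image of euclidean length $O(1/r)$.
Now sum over $r=n,2n,4n,\ldots$.
\end{proof}

\begin{lemma}
\label{Lem:Surface}
Suppose that $S$ is an oriented kleinian surface with non-empty boundary.
Then the planar order on $\bdy\cover S$ is continuous.
\end{lemma}

\begin{proof}
If $S$ is a disc there are no ideal points.
Otherwise, give $S$ a flat or hyperbolic metric with geodesic boundary.
So $\cover S$ is a strip or a convex subset of $\HH^2$.
The ideal points of the completion are the two ends of the strip, or the limit points in $\bdyi\HH^2$.
Two points of $\bdy\cover S$ sufficiently near the same ideal point are joined by a geodesic missing $B_n$.
So Lemma~\ref{Lem:Floyd} gives (C1).
\end{proof}

Suppose that $S$ is a good surface in a kleinian sutured manifold $N$, that $N$ and its decomposition are taut, and that $\pi_1(S)$ is geometrically finite.
A \emph{cluster} is a connected union of finitely many pieces of $\cover N$.
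A \emph{branch} of a cluster $X$ is the closure of a component of $\cover N-X$.
Each branch meets $X$ in exactly one face.

\begin{lemma}
\label{Lem:Branches}
For every $\epsilon>0$ there is a cluster all of whose branches have size less than $\epsilon$.
\end{lemma}

\begin{proof}
Let $X$ be the union of the pieces meeting $B_n$.
Suppose that a branch meets $X$ in the face $F$.
Then $F$ misses $B_n$.
Since $\pi_1(S)$ is undistorted, the geodesics of $F$ are quasigeodesics of $\cover N$, with constants independent of $F$.
By Lemma~\ref{Lem:Floyd}, the size of $F$ is $O(1/n)$.

Suppose that $y$ lies in the branch.
A shortest path from $o$ to $y$ meets $F$, and afterwards misses $B_n$.
Applying Lemma~\ref{Lem:Floyd} again, $\iota(y)$ is within $O(1/n)$ of $\iota(F)$.
So it suffices to take $n$ large.
\end{proof}

\section{Gluing two regions}
\label{Sec:Two}

Suppose that $X$ and $X'$ are regions with taut orders, and that $X'$ is glued above $X$ along the face $F$.
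The goal of this section is to order $s(X\cup X')$.

Let $Q$ be the set of corners of $F$.
By Lemma~\ref{Lem:Corners} the two regions induce the same circular order on $Q$.
Each corner has an immediate successor and an immediate predecessor along $\bdy F$.
So each cut of $Q$ either corresponds to a side of $F$, or has neither a first nor a last element.
In the latter case we call the cut \emph{ideal}.
For a cut $\kappa$, let $X[\kappa]\subset s(X)$ and $X'[\kappa]\subset s(X')$ be the gaps over $\kappa$.
By (T1), if $X$ owns the side $a$ then $X[a]$ is the interior of $a$, and similarly for $X'$.

\begin{definition}
\label{Def:Glued}
The \emph{glued order} on $s(X\cup X')$ is obtained from $Q$ as follows.
\begin{itemize}
\item Into each side we insert the gap of the region that does not own it.
\item Into each ideal cut $\kappa$ we insert $X[\kappa]$ followed by $X'[\kappa]$.
\end{itemize}
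\end{definition}

The following is immediate.

\begin{lemma}
\label{Lem:Restrict}
On the surviving points of either region, the glued order agrees with the given one.
Suppose that $p$ and $q$ come from the same region and that $[p,q]$ contains no corner of $F$.
Then all of $[p,q]$ comes from that region. \qed
\end{lemma}

\begin{lemma}
\label{Lem:Taut}
The glued order is taut.
\end{lemma}

\begin{proof}
Property (T1) is local, and is clear away from the corners.
Suppose that the corner $p$ ends the side $a$ and begins the side $b$.
Breaking symmetry, suppose that $X$ owns $b$.
Then the suture of $X\cup X'$ arrives at $p$ along a final segment of $X[a]$ and leaves along an initial segment of $X'[b]$.
These are the gaps that we inserted on either side of $p$.
This proves (T1).

We check (T2) and (T3) for $R_+$; the argument for $R_-$ is the same.
We use the notation $R$ and $P_a$ of Section~\ref{Sec:Sutured}.
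Old components satisfy (T2) by Lemma~\ref{Lem:Restrict}.
Applying (T2) to $R$, we see that $\bdy P_a-a$ lies in $X[a]$, in its planar order.
So the order on the boundary of an enlarged component is obtained from a planar order by substituting $\bdy P_a-a$ for the interior of each side $a$.
The planar order of the enlarged component is obtained by the same substitution.
This proves (T2).

Two old components do not link, by Lemma~\ref{Lem:Restrict}.
Suppose that two enlarged components link.
Sending each inserted gap $X[a]$ to the midpoint of $a$, we find two components of $R_+(X')$ that link, a contradiction.
Finally, by (T3) for $X$, the boundary of an old component lies in a single gap $J$ of $\bdy R\subset s(X)$.
The set $J$ contains no corner of $F$, so it remains convex in the glued order.
It misses the boundary of every enlarged component.
This proves (T3).
\end{proof}

\begin{lemma}
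\label{Lem:Continuous}
Suppose that $\iota\from X\cup X'\to\HH^3$ is continuous.
Suppose that the orders on $s(X)$ and $s(X')$, and the planar order on $\bdy F$, are continuous.
Then the glued order is continuous.
\end{lemma}

\begin{proof}
Suppose that $\kappa$ is an ideal cut of $Q$.
By continuity for $\bdy F$, the images of corners approaching $\kappa$, from either side, converge to a single point $\xi_\kappa$.
In the completion of $s(X)$, the cut $\kappa$ corresponds to a closed interval (possibly a point) whose ends are limits of these corners.
So the extension of $\iota$ sends both ends to $\xi_\kappa$.
The same holds for $X'$.

We now check (C1) at an ideal point $z$ of the completion of $s(X\cup X')$.
If $z$ is interior to one of the inserted gaps, then we use continuity for $X$ or for $X'$.
Otherwise $z$ lies over an ideal cut $\kappa$.
It comes before $X[\kappa]$, between $X[\kappa]$ and $X'[\kappa]$, or after $X'[\kappa]$.
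In each case, surviving points of $s(X)$ that approach $z$ can accumulate, in the completion of $s(X)$, only at the ends of the interval corresponding to $\kappa$.
So their images converge to $\xi_\kappa$.
The same holds for points of $s(X')$.
\end{proof}

Different faces may insert their gaps at the same place.
The next lemma shows that the second rule of Definition~\ref{Def:Glued} resolves all such conflicts consistently.
This is what will make our orders equivariant.

\begin{lemma}
\label{Lem:Associative}
Suppose that $X$, $X_1$, and $X_2$ are regions with taut orders.
Suppose that $X_1$ and $X_2$ are glued to $X$ along disjoint faces $F_1$ and $F_2$.
Then the glued orders for $(X\cup X_1)\cup X_2$ and $(X\cup X_2)\cup X_1$ agree.
\end{lemma}

\begin{proof}
Let $Q_i$ be the set of corners of $F_i$.
In this proof we count all corners as points of $X$.
We work in the order for $(X\cup X_1)\cup X_2$, and check that it obeys Definition~\ref{Def:Glued} for the face $F_1$.

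On the points of $X_1$ together with $Q_1$ it agrees with the order of $X_1$, by Lemma~\ref{Lem:Restrict}.
On the points of $X$ and $X_2$ it agrees with the glued order for $X\cup X_2$.
This is because Definition~\ref{Def:Glued} commutes with deleting points that are not corners.
So it only remains to check how the points of $X_1$ are placed, among the others, over an ideal cut $\kappa_1$ of $Q_1$.
They are correctly placed relative to the points of $X$, by construction.

Reversing all orders exchanges ``above'' and ``below'' in Definition~\ref{Def:Glued}.
So we may assume that $X_1$ is above $X$.
For a contradiction, suppose that a point $y_2$ of $X_2$ comes after a point $y_1$ of $X_1$ in the gap over $\kappa_1$.
No point of $X$ comes after $y_1$ in this gap.
So $[y_1,y_2]$ misses $Q_2$.
Thus $y_1$ and $y_2$ lie, in that order, over a single cut $\kappa_2$ of $Q_2$.
They come from opposite sides of $F_2$.
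We deduce that $\kappa_2$ is ideal and that $X_2$ is also above $X$.
Hence no point of $X$ comes after $y_2$ over $\kappa_2$, nor over $\kappa_1$.

Both cuts are ideal.
So, for every point $x$ of $X$, the open interval from $y_2$ to $x$ meets both $Q_1$ and $Q_2$.
Taking $x$ alternately in $Q_1$ and $Q_2$, we find that these sets link.
But $F_1$ and $F_2$ are disjoint upper faces of $X$.
This contradicts Lemma~\ref{Lem:Corners}.
\end{proof}

\section{Gluing a tree of regions}
\label{Sec:Tree}

We now prove the inductive step.

\begin{proposition}
\label{Prop:Step}
Suppose that $(N,s)$ is taut and kleinian.
Suppose that $S\subset N$ is good, that $\pi_1(S)$ is geometrically finite, and that the decomposition $(N',s')$ is taut.
Suppose that each component of $N'$ has a coast, with respect to the restriction of $\iota$ to one of its lifts.
Then $N$ has a coast.
\end{proposition}

\begin{proof}
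We translate the given coasts to all of the pieces of $\cover N$.
This is well defined because each coast is invariant under the stabiliser of its piece.
The translates are continuous because isometries of $\HH^3$ extend to homeomorphisms of the closed ball.

Suppose that $X$ is a cluster with at least two pieces.
We cut it along any one of its interior faces, order the two smaller clusters by induction, and take the glued order.
By Lemma~\ref{Lem:Associative} and induction, the result does not depend on the choice of face.
It is taut by Lemma~\ref{Lem:Taut}.
It is continuous by Lemmas~\ref{Lem:Surface} and~\ref{Lem:Continuous}.

Any finite subset of $s(\cover N)$ lies in $s(X)$ for all sufficiently large clusters $X$.
By Lemma~\ref{Lem:Restrict}, its circular order does not depend on $X$.
This defines a circular order on $s(\cover N)$.
The construction uses only the coasts of the pieces and the coorientation of $S$.
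So the order is invariant under $\pi_1(N)$.

We next check that the order is taut.
A compact subarc of $s(\cover N)$ lies in $s(X)$ for all large $X$; this gives (T1).
A tripod in $R_\pm(\cover N)$ lies in $R_\pm(X)$ for all large $X$; this gives (T2).
Consider two proper arcs in distinct components of $R_+(\cover N)$, or of $R_-(\cover N)$.
For large $X$ they are disjoint proper arcs in $R_+(X)$, or in $R_-(X)$.
By (T2) and (T3) for $X$, their endpoints do not link.
This gives (T3).

Finally we check (C2).
Fix $\epsilon>0$ and let $X$ be the cluster given by Lemma~\ref{Lem:Branches}.
Choose a finite set $A\subset s(X)$ dividing $s(X)$ into closed intervals of size less than $\epsilon$.
A point of $A$ may lie in the interior of a side of a face along which a branch is attached.
If so, we replace it by the two corners of that side.
The side has size less than $\epsilon$, so all of the intervals still do.
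Now $A$ lies in $s(\cover N)$.

Suppose that $p$ and $q$ are consecutive points of $A$.
Suppose that $y\in s(\cover N)$ lies in $[p,q]$ but not in $X$.
So $y$ lies in a branch, attached along a face $F$.
Take a cluster containing $X$ and $y$, and cut it along $F$.
By Lemma~\ref{Lem:Restrict}, the interval $[p,q]$ contains a corner of $F$.
This corner lies in $s(X)$, and its image is within $\epsilon$ of $\iota(y)$.
Thus the interval $[p,q]$ of $s(\cover N)$ has size at most $3\epsilon$.
\end{proof}

\section{Proving the theorems}
\label{Sec:Proof}

We use two standard facts about finitely generated subgroups of kleinian groups.
\begin{enumerate}
\item[(K1)] A finitely generated subgroup of a geometrically finite group of infinite covolume is geometrically finite. This is due to Thurston; see~\cite[Proposition~7.1]{Morgan}.
\item[(K2)] Suppose that $H$ is a finitely generated subgroup of a lattice $G$, and is not geometrically finite. Then there are finite-index subgroups $H_0<H$ and $G_0<G$ so that $H_0$ is normal in $G_0$, with quotient $\ZZ$. This follows from tameness~\cite{Agol, CG} and the covering theorem~\cite{Canary}.
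\end{enumerate}

\begin{proposition}
\label{Prop:Coast}
Suppose that $(N,s)$ is taut and kleinian, of infinite covolume.
Then $N$ has a coast.
\end{proposition}

\begin{proof}
We induct on the length of a hierarchy given by Theorem~\ref{Thm:Gabai}.
By (K1), all surfaces and components in the hierarchy are kleinian, of infinite covolume.
For a product $R\times[-1,1]$ the planar order on $\bdy\cover R$ is taut and invariant.
It is continuous by Lemma~\ref{Lem:Surface}.
The inductive step is Proposition~\ref{Prop:Step}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Sutured}]
Take $K$ to be the completion of a coast.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
Set $G=\pi_1(M)$.
Suppose first that $M$ fibres over the circle.
The fibre subgroup is normal, so $G$ acts on the circle at infinity of the fibre.
Bowditch~\cite{Bowditch} provides the desired map.
So we assume that $M$ does not fibre.

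Remove small open horoball neighbourhoods of the cusps to obtain a compact manifold $N$.
Let $\iota\from\cover N\to\HH^3$ be the inclusion.
On each boundary torus choose two parallel, oppositely oriented, essential curves.
Let $s$ be the union of these.
The surfaces $R_\pm$ consist of incompressible annuli, so $(N,s)$ is taut.
Also, $H_2(N,\bdy N)\neq0$.
By Theorem~\ref{Thm:Gabai} there is a non-separating good surface $S$ whose decomposition $(N',s')$ is taut.

We claim that $H=\pi_1(N')$ is geometrically finite.
It lies in the kernel of the surjection $\phi\from G\to\ZZ$ dual to $S$.
If the claim fails then (K2) gives subgroups $H_0$ and $G_0$.
Since $\phi$ is trivial on $H_0$ but not on $G_0$, we have $H_0=G_0\cap\ker\phi$.
So $\ker\phi$ is finitely generated.
By Stallings' theorem~\cite{Stallings} the manifold $M$ fibres, a contradiction.

The group $H$ has infinite index in $G$.
So $N'$ has a coast by Proposition~\ref{Prop:Coast}, and $\pi_1(S)$ is geometrically finite by (K1).
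By Proposition~\ref{Prop:Step} the manifold $N$ has a coast.
Let $K$ be its completion.
Then $G$ acts on $K$, and $\iota$ extends to a continuous equivariant map $f$ from $K$ to the closed ball.

A sequence in $s(\cover N)$ that approaches an ideal point leaves every compact subset of $\cover N$.
So $f$ sends ideal points to $\bdyi\HH^3$.
Each component $\ell$ of $s(\cover N)$ is a properly embedded line in a horosphere.
Thus $f$ sends both ends of the open interval $\ell\subset K$ to the centre $c_\ell$ of that horosphere.
Define $\Phi\from K\to\bdyi\HH^3$ to equal $c_\ell$ on each $\ell$, and to equal $f$ elsewhere.
This is equivariant.

The intervals $\ell$ are disjoint and $f$ is uniformly continuous.
So, for each $\epsilon>0$, only finitely many of the sets $f(\ell)$ have diameter greater than $\epsilon$.
Changing $f$ on these finitely many intervals gives a continuous map within $\epsilon$ of $\Phi$.
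Thus $\Phi$ is continuous.
\end{proof}

\begin{remark}
The last two paragraphs apply equally in the setting of Theorem~\ref{Thm:Sutured}, provided that all sutures are parabolic.
They then give an equivariant map from a circle onto the limit set.
\end{remark}

\begin{remark}
Suppose that $M$ is the complement of a non-fibred hyperbolic knot.
We may take $s$ to be a pair of meridians and $S$ to be any minimal genus Seifert surface.
The corners of each lift of $S$ then occur in $K$ in their planar order.
So the curve $\Phi$ runs through the limit set of every lift of $S$ in its natural order, as the classical map does for a fibre.
\end{remark}

\section{From one veering triangulation to infinitely many maps}
\label{Sec:Many}

The goal of this section is to prove Theorem~\ref{Thm:Many}.
We factor the map of~\cite{MSS} through a dendrite, and then find new ways to travel around that dendrite.

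\subsection{The upper dendrite}

Suppose that $\calV$ is a finite transverse veering triangulation of $M$.
Set $G=\pi_1(M)$.
We need the following facts from~\cite{FSS} and~\cite[Sections~2--6 and~13]{MSS}.
\begin{enumerate}
\item[(V1)] The group $G$ acts on the veering circle, preserving its orientation and preserving two laminations, called \emph{upper} and \emph{lower}.
The complementary regions of each are \emph{crowns}, one per cusp.
The vertices of a crown are its cusp and a bi-infinite sequence of \emph{thorns}, which converges to the cusp in both directions.
Leaves not bounding a crown are \emph{interior}.
In either lamination, the closures of the interior leaves and of the crowns are pairwise disjoint.
An upper and a lower leaf never share an endpoint.
\item[(V2)] There is a Cannon--Thurston map $\Psi$ from the veering circle to $\bdyi\HH^3$.
Each fibre is the vertex set of the two crowns of a cusp, or the endpoints of an interior leaf, or a single point.
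\item[(V3)] The group $G$ acts on a plane, the \emph{link space}, preserving transverse upper and lower foliations.
Their leaves correspond to the interior leaves and to the chords from cusps to their thorns.
The latter are the \emph{cusp leaves}, and are dense.
A lower leaf crosses upper leaves in the order in which their chords are nested, and crosses at most one leaf of each cusp.
If a lower ray does not end at a cusp, then the upper leaves crossing it nest down to its endpoint.
\end{enumerate}

We say that $\calV$ has \emph{orientable foliations} if $G$ preserves a coorientation of the upper foliation.
We assume this from now on.
For the figure-eight knot, the foliations are lifts of the eigenfoliations of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ on the punctured torus.
The eigenvalues are positive, so the assumption holds.

Form a quotient $D$ of the veering circle by collapsing the endpoints of each interior upper leaf, and the vertices of each upper crown.
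We call the resulting points \emph{regular points} and \emph{cusps}, respectively.
We call all other points of $D$ \emph{ends}.
By (V2), the map $\Psi$ factors through a continuous equivariant map $\psi\from D\to\bdyi\HH^3$.

A limit of distinct leaves or crowns is a leaf or a point.
So the relation defining $D$ is closed, and $D$ is a Peano continuum.
The convex hulls of its classes partition the closed disc.
An arc joining two distinct hulls meets uncountably many of them, by Sierpi\'nski's theorem.
Taking the arc to be straight, we find an interior leaf separating the two.
So any two points of $D$ are separated by a third.
That is, $D$ is a dendrite; see~\cite[Chapter~X]{Nadler}.

A \emph{direction} at $t\in D$ is a component of $D-\{t\}$.
The directions correspond to the complementary intervals of the class of $t$ in the circle.
So there is one direction at an end and there are two at a regular point.
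At a cusp, the orientation of the circle orders the directions like $\ZZ$.
Thus the cut points of $D$ are the regular points and the cusps.

We call a direction at a cut point \emph{positive} if the coorientation of the adjacent upper leaves points into it, and \emph{negative} otherwise.
A direction at a cusp is adjacent to two cusp leaves.
These give the same sign, because nearby leaves run parallel to both.
The signs are invariant under $G$.
They are opposite at a regular point and they alternate at a cusp.
An arc in $D$ \emph{turns} at an interior point if its two directions there have the same sign.

\begin{lemma}
\label{Lem:Turns}
\leavevmode
\begin{enumerate}
\item An arc between two cut points has finitely many turns.
\item Every direction at a cusp begins with an arc, without turns, that ends at another cusp.
\item Suppose that an arc from a cut point to an end $\zeta$ has infinitely many turns. Then $\{\zeta\}$ is a fibre of $\psi$.
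\end{enumerate}
\end{lemma}

\begin{proof}
Collapsing upper leaves maps the link space onto the set of cut points.
By (V3), a segment of a lower leaf maps onto an arc without turns.
Any two points of the link space are joined by a path made of finitely many segments of leaves.
This gives (1).
For (2), take a lower segment that leaves an adjacent cusp leaf on the appropriate side and ends on another cusp leaf.

Suppose that $\{\zeta\}$ is not a fibre.
By (V2), the point $\zeta$ is the endpoint of a lower ray.
By (V3), the image of this ray has no turns and converges to $\zeta$.
All arcs to $\zeta$ share a final segment with it.
With (1), this gives (3).
\end{proof}

\subsection{Tours}

Fix $k\geq2$.
We call the elements of $\ZZ/2k\ZZ$ \emph{levels}.

\begin{definition}
Suppose that $t$ is a cut point.
A \emph{visit} at $t$ is a pair $(b,j)$, where $j$ is a level and $b$ is a direction at $t$ of sign $(-1)^j$.
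We circularly order the visits at $t$, first by their levels.
At a cusp, we order the visits of level $j$ by increasing $b$ if $j\neq0$, and by decreasing $b$ if $j=0$.
\end{definition}

These circular orders are invariant under $G$.

Suppose that $Y\subset D$ is the tree spanned by finitely many, and at least two, cut points.
By Lemma~\ref{Lem:Turns}(1) we may subdivide $Y$ into finitely many edges without turns.
Take $2k$ copies of each edge, called \emph{strands}, indexed by the half-integers modulo $2k$.
Suppose that an edge leaves the vertex $v$ in the direction $b$.
We say that the visit $(b,j)$ \emph{departs} from $v$ along strand $j-\frac12$ and \emph{returns} along strand $j+\frac12$.
The two ends of an edge have opposite signs.
So each strand departs from one of its ends and returns to the other.

At each vertex, consider only the visits whose directions meet $Y$.
Join the returning strand of each to the departing strand of the next.
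The result is a closed one-manifold $K_Y$, the \emph{tour} of $Y$, together with a map $K_Y\to Y$.
At a vertex of valence two that is not a turn, each strand is joined to the strand with the same index.
So $K_Y$ does not depend on the subdivision.

\begin{lemma}
\label{Lem:Tour}
Each $K_Y$ is a circle.
Suppose that $Y\subset Y'$.
Then collapsing the strands outside of $Y$ gives a monotone surjection $K_{Y'}\to K_Y$, which covers the retraction $Y'\to Y$.
\end{lemma}

\begin{proof}
If $Y$ is a single edge then each strand $i$ is followed by strand $i+1$.
So $K_Y$ is a circle.
Now attach a new edge at a vertex $v$, in the direction $b$.
At its free end, strand $j-\frac12$ is joined to strand $j+\frac12$, for each visit $(b,j)$.
So the effect on the tour is to insert $k$ arcs, each running out and back along the new edge.
The lemma follows by induction.
\end{proof}

Let $K$ be the inverse limit of the tours.
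The trees spanned by finitely many cusps form a countable cofinal family.
An inverse limit of a sequence of circles, under monotone surjections, is a circle~\cite{Capel}.
So $K$ is a circle.
The group $G$ permutes the tours, preserving the indices of strands, and so acts on $K$.
The dendrite $D$ is the inverse limit of the trees $Y$ under the retractions~\cite[Chapter~X]{Nadler}.
Thus we have a continuous equivariant surjection $q\from K\to D$.
We define
\[
\Phi_k=\psi\circ q.
\]
This is a Cannon--Thurston map for $M$.

\subsection{Fibres}

\begin{lemma}
\label{Lem:Fibres}
The fibre of $q$ over a regular point has exactly $2k$ points.
The fibre over a cusp is infinite.
The fibre over an end has at most $k$ points.
Furthermore, $\Phi_k$ has a fibre which is a single point.
\end{lemma}

\begin{proof}
A regular point interior to $Y$ has $2k$ preimages in $K_Y$, and enlarging $Y$ does not change them.
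The number of preimages of a cusp grows without bound as more directions are added.

Suppose that $\zeta$ is an end.
For a cut point $t$, let $b_t$ be the direction containing $\zeta$.
The set $q^{-1}(b_t)$ consists of $k$ open intervals, one for each visit $(b_t,j)$.
So each point $x$ of $q^{-1}(\zeta)$ has a \emph{level at $t$}.
Fix an arc to $\zeta$.
As $t$ moves along it towards $\zeta$ these intervals nest.
For each $Y$, they eventually collapse to points of $K_Y$.
Thus two points of $q^{-1}(\zeta)$ are equal if they have the same level at points $t$ arbitrarily near $\zeta$.
So the fibre has at most $k$ points.

We now choose a particular end.
Start at any cusp, and use Lemma~\ref{Lem:Turns}(2) to travel to another cusp $v$ without turning.
Let $b$ be the direction at $v$ that points back along our arc.
Leave $v$ in the direction $b+2$, which has the same sign.
Travel without turning to another cusp, and repeat.
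This gives an embedded ray in the dendrite, which converges to some point $\zeta$.
By Lemma~\ref{Lem:Turns}(1) and~(3), the point $\zeta$ is an end and $\{\zeta\}$ is a fibre of $\psi$.

Suppose that $q(x)=\zeta$.
Strands keep their indices between turns, so the level of $x$ is constant there.
Consider the turn at $v$.
The interval of level $i$, just before $v$, reaches $v$ along strand $i-\frac12$ and leaves along strand $i+\frac12$.
So it contains exactly those visits at $v$ that lie between $(b,i-1)$ and $(b,i+1)$.
The visit $(b+2,j)$ comes after $(b,j)$ if $j\neq0$, and before it if $j=0$.
Thus, if $x$ has level $j$ just after $v$, then just before $v$ it has level
\[
\theta(j)=
\begin{cases}
j+1 & \text{if } j\neq0,\\
-1 & \text{if } j=0.
\end{cases}
\]
The image of $\theta^{2k}$ is $\{0,-1\}$.
Each point $t$ of the ray is followed by infinitely many turns.
So the level of $x$ at $t$ is $0$ or $-1$, and the sign of $b_t$ determines which.
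Thus $x$ is unique, and $\{x\}$ is a fibre of $\Phi_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Many}]
By (V1) and (V2), a fibre of $\psi$ is a single regular point, or consists of at most two ends, or contains a cusp.
By Lemma~\ref{Lem:Fibres} the corresponding fibre of $\Phi_k$ has exactly $2k$ points, at most $2k$ points, or infinitely many points, respectively.
The same lemma shows that $\Phi_k$ is primitive.
The cardinality of a largest finite fibre is invariant under equivalence.
By (V2), it is two for the map induced by a veering triangulation.
\end{proof}

\subsection{Questions}

Definition~\ref{Def:Glued} uses the orientation of the manifold, so our proof does not reach the non-orientable case.

\begin{question}
Does every non-orientable cusped hyperbolic three-manifold of finite volume have a Cannon--Thurston map?
\end{question}

Calegari and Loukidou~\cite{CL} show that, for closed manifolds, a certain class of invariant curves corresponds exactly to the pseudo-Anosov flows without perfect fits.
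We have not compared our coasts with flows.

\begin{question}
Is the map given by a coast a uniform limit of embeddings?
If so, does it recover a flow of Gabai and Mosher for the same hierarchy?
\end{question}

\end{document}
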